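\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Spectrum maximising products are generically unique in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{spectrum maximising product} of a finite set of matrices is a product whose normalised spectral radius equals the joint spectral radius. Bochi and Laskawiec found an open set of pairs of $2\times 2$ matrices having two essentially different such products. We prove that in every dimension $d\geq 4$ almost every tuple of real or complex matrices has at most one, and we deduce a criterion for the uniqueness of the Barabanov norm. The main step is to show that a word of any length is determined, up to rotation, by the characteristic polynomial of the corresponding product of generic $4\times 4$ matrices. It also follows that traces in $\SL_{12}(\CC)$ separate the conjugacy classes of a free group, and that these classes can be separated in finite quotients of polynomial size.
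\\
\\
MSC codes: 15A18, 15A60, 15A24, 20E05.
\end{abstract}

\section{Introduction}

Let $\KK$ be $\RR$ or $\CC$, and let $\A=(A_1,\ldots,A_r)\in\Mat_d(\KK)^r$. For a nonempty word $\omega=(\omega_1,\ldots,\omega_n)$ over the alphabet $\{1,\ldots,r\}$ we write $|\omega|=n$ and $A_\omega=A_{\omega_n}\cdots A_{\omega_1}$. The joint spectral radius of $\A$, defined by Rota and Strang \cite{RS}, is
\[\varrho(\A)=\lim_{n\to\infty}\max_{|\omega|=n}\|A_\omega\|^{1/n}=\sup_{\omega}\rho(A_\omega)^{1/|\omega|},\]
where $\rho$ is the ordinary spectral radius and the second equality is the theorem of Berger and Wang \cite{BW}. Two words are \emph{rotation equivalent}, written $\omega\sim\omega'$, if one is a cyclic shift of the other. A word is \emph{primitive} if it is not a power of a shorter word. Since rotating a word or raising it to a power does not change $\rho(A_\omega)^{1/|\omega|}$, we define a \emph{spectrum maximising product} to be a rotation class of primitive words attaining the supremum. The tuple has the \emph{finiteness property} if there is at least one.

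The finiteness property was conjectured to hold always by Lagarias and Wang \cite{LW}, and was shown to fail by Bousch and Mairesse \cite{BM}. Maesumi \cite{Mae} conjectured that it holds almost everywhere. Morris \cite{Mo1} constructed open sets of tuples on which a single word is spectrum maximising and the Barabanov norm (defined below) is unique. Behaviour of this kind is often observed in computations. A single dominant product is the basic hypothesis of the invariant polytope algorithm \cite{GP1} and of Protasov's description of Barabanov norms \cite{Pr}, while several competing products call for additional work \cite{GP2}. The natural question, posed as \cite[Question 1.3]{BL}, is whether almost every tuple has exactly one spectrum maximising product.

This question has an existence half, which is Maesumi's conjecture, and a uniqueness half. Bochi and Laskawiec \cite{BL} showed that uniqueness fails for $d=r=2$: there is an open set of pairs for which both $A_1^2A_2A_1A_2^2$ and its mirror image are spectrum maximising. The tie is caused by an identity, since these two products have the same eigenvalues for all $2\times 2$ matrices. They observed that no analogous phenomenon is known in higher dimensions. To exclude one, it is necessary to rule out identities between words of unbounded length while the dimension stays fixed. In this article we do so for all $d\geq 4$.

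Call $\A$ \emph{generic} if its real coordinates are algebraically independent over $\QQ$. By the real coordinates we mean the matrix entries if $\KK=\RR$, and their real and imaginary parts if $\KK=\CC$. The tuples which are not generic form a countable union of proper real algebraic sets, which is meagre and has Lebesgue measure zero.

\begin{theorem}\label{th:smp}
Let $d\geq 4$ and let $\A\in\Mat_d(\KK)^r$ be generic. If $\omega$ and $\omega'$ are primitive words such that
\[\rho(A_\omega)^{1/|\omega|}=\rho(A_{\omega'})^{1/|\omega'|},\]
then $\omega\sim\omega'$. In particular, almost every tuple in $\Mat_d(\KK)^r$ has at most one spectrum maximising product.
\end{theorem}

Thus for $d\geq 4$ the question in \cite{BL} is equivalent to Maesumi's conjecture. Generic uniqueness of maximising measures is known in infinite-dimensional spaces of matrix cocycles \cite{LT}. The difficulty in Theorem \ref{th:smp} is that only finitely many parameters may be varied.

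Our second theorem concerns norms. A \emph{Barabanov norm} for $\A$ is a norm on $\KK^d$ satisfying
\[\max_{1\leq a\leq r}\|A_ax\|=\varrho(\A)\|x\|\qquad\text{for all }x\in\KK^d.\]
If $\A$ is irreducible, meaning that its matrices have no common invariant subspace other than $\{0\}$ and $\KK^d$, then $\varrho(\A)>0$ and such a norm exists \cite{Ba,Wi}. We call the norm unique if any two are proportional. A sequence $(i_m)_{m\geq1}$ of letters is \emph{extremal} if $\|A_{i_m}\cdots A_{i_1}\|/\varrho(\A)^m$ is bounded away from zero. It is \emph{uniformly recurrent} if each of its finite blocks reappears infinitely often with bounded gaps.

\begin{theorem}\label{th:bar}
Let $d\geq 4$ and $r\geq 2$, and let $\A\in\Mat_d(\KK)^r$ be generic. Suppose that every uniformly recurrent extremal sequence for $\A$ is periodic. Then $\A$ has exactly one spectrum maximising product and a unique Barabanov norm.
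\end{theorem}

The criteria of \cite{Mo1,Pr} assume that the optimal sequences agree with one another, or that a single product dominates. In Theorem \ref{th:bar} the agreement is a conclusion. For generic tuples, the only possible source of non-uniqueness is an aperiodic uniformly recurrent extremal sequence.

Both theorems rest on the following algebraic statement.

\begin{theorem}\label{th:words}
Let $\omega$ and $\omega'$ be nonempty words over $\{1,\ldots,r\}$. If $A_\omega$ and $A_{\omega'}$ have the same characteristic polynomial for every $\A\in\Mat_4(\CC)^r$, then $\omega\sim\omega'$. The same conclusion holds if $\tr A_\omega=\tr A_{\omega'}$ for every $\A\in\Mat_6(\CC)^r$.
\end{theorem}

It is easy to separate words of length $n$ using $n\times n$ matrices, for instance by the construction of characteristic words in \cite{Mo1}. The content of Theorem \ref{th:words} is that the dimension does not depend on the length.

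The corresponding problem for words which may contain inverses has its own history. Horowitz \cite{Ho} found arbitrarily large families of pairwise non-conjugate elements of a free group which have equal traces in every representation into $\SL_2(\CC)$. Lawton, Louder and McReynolds \cite{LLM} studied the question of whether pairs of this kind exist for $\SL_N(\CC)$ for every $N$. Theorem \ref{th:words} leads to a negative answer.

\begin{theorem}\label{th:free}
Let $F$ be a free group of finite rank, and let $g,h\in F$ be non-conjugate. Then $g$ and $h$ have different characteristic polynomials in some representation $F\to\SL_8(\CC)$, and different traces in some representation $F\to\SL_{12}(\CC)$. In each case one representation can be chosen which works for all non-conjugate pairs.
\end{theorem}

It was shown in \cite{LLM} that a statement of this kind gives a polynomial bound for conjugacy separability. To our knowledge no polynomial bound was previously known for free groups.

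\begin{corollary}\label{co:sep}
For each free group $F$ of finite rank, with a fixed basis, there is a constant $C$ with the following property. Any two non-conjugate elements of length at most $\ell$ have non-conjugate images under some homomorphism $F\to\GL_8(\FF_p)$, where $p\leq C\ell$ is prime. In particular they remain non-conjugate in a quotient of order at most $(C\ell)^{64}$.
\end{corollary}

Two questions are left open. We do not prove Maesumi's conjecture, nor that the hypothesis of Theorem \ref{th:bar} holds almost everywhere. We also do not settle the case $d=3$, where our argument gives only the partial result noted at the end of \S\ref{ss:words}.

In \S\ref{se:ex} we give examples which show the role of the hypotheses. The proofs occupy \S\ref{se:proofs}, and in \S\ref{se:phase} we describe how the method is related to earlier work on phase retrieval.

\section{Examples}\label{se:ex}

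{\bf Example 1}. Let $d=r=2$ and $\omega=(1,1,2,1,2,2)$, and let $\omega'$ be $\omega$ read backwards. Then $\omega\nsim\omega'$, but $A_\omega$ and $A_{\omega'}$ have the same characteristic polynomial for every pair $\A$. Both are spectrum maximising on a nonempty open set of pairs. This is the example of \cite{BL}, and it shows that Theorems \ref{th:smp} and \ref{th:words} are false in dimension two.

\medskip

{\bf Example 2}. Let $d\geq 4$ and $r=d+1$. For $1\leq a\leq d$ let $A_a$ be the projection onto the $a$th coordinate axis, and let $A_{d+1}$ be half of a cyclic permutation matrix. Then $\A$ is irreducible and all of its uniformly recurrent extremal sequences are periodic, but it has $d$ spectrum maximising products and infinitely many non-proportional Barabanov norms. Genericity is therefore needed in Theorems \ref{th:smp} and \ref{th:bar}. (This adapts an example in \cite{Mo1}.)

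\begin{proof}
A subspace invariant under the projections is a sum of axes, and the permutation then forces it to be trivial. In the Euclidean norm we see that $\varrho(\A)=1$ and that each of the first $d$ letters is spectrum maximising. A uniformly recurrent extremal sequence cannot contain the letter $d+1$, and hence must be constant. For any weights $t_1,\ldots,t_d\in[1,2]$, the norm $\max_a t_a|x_a|$ is a Barabanov norm.
\end{proof}

The third example explains why the proof below uses four dimensions. For a word $\omega$ of length $n$, with letters indexed by $\ZZ_n=\ZZ/n\ZZ$, put $\zeta=e^{2\pi i/n}$ and define the Fourier coefficients
\begin{equation}\label{eq:fourier}
c_a(m)=\frac1n\sum_{j\in\ZZ_n\colon\omega_j=a}\zeta^{jm}\qquad(1\leq a\leq r,\ m\in\ZZ_n).
\end{equation}
Coupling three scalar blocks in a cycle, in the manner of Lemma \ref{le:identity} below, recovers the products $c_{a_1}(m_1)c_{a_2}(m_2)c_{a_3}(m_3)$ with $m_1+m_2+m_3=0$. These do not always determine the word.

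\medskip

{\bf Example 3}. The word $\omega=(1,2,2,1,1,1,1,2,1,1,2,2,2,2)$ is not rotation equivalent to its reverse, but the two words have the same triple products.

\begin{proof}
The cyclic sequence of run lengths is $1,2,4,1,2,4$, which is not a rotation of its reverse. Shifting by $7$ exchanges the two letters, so $c_a(m)=0$ for all even $m\neq0$. If $m_1+m_2+m_3=0$ in $\ZZ_{14}$ then some $m_j$ is even, so the triple product vanishes unless this $m_j$ is zero. In that case it is real, because $c_2(m)=-c_1(m)$ for $m\neq 0$ and $c_a(-m)=\overline{c_a(m)}$. Reversal replaces every triple product by its complex conjugate, and so changes none of them.
\end{proof}

\section{Proofs of Theorems \ref{th:smp}--\ref{th:free} and Corollary \ref{co:sep}}\label{se:proofs}

\subsection{Proof of Theorem \ref{th:words}}\label{ss:words}

The second assertion follows from the first. Indeed, the coefficients of the characteristic polynomial of a $4\times4$ matrix are, up to sign, the traces of its exterior powers, and these have size at most $6$. We may therefore apply the trace identity to the exterior powers of a $4\times 4$ tuple, padded with zeros.

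Assume then that the characteristic polynomials agree in dimension four. Taking every $A_a$ equal to $2I$ shows that the words have the same length $n$. We index their letters by $\ZZ_n$ and use the notation \eqref{eq:fourier}. Every object attached to $\omega$ has a counterpart attached to $\omega'$, which we mark with a prime.

The plan is to evaluate the identity on matrices built from one $2\times2$ block and two scalar blocks. The scalar blocks select two frequencies. The $2\times2$ block supplies an auxiliary vector whose Fourier coefficients are nonzero at all the frequencies that matter, and this allows us to compare the phases of $c_a$ and $c'_a$.

On the space of functions $\ZZ_n\to\CC$, let $S$ be the shift given by $(Sf)(j+1)=f(j)$, and let $\Pi_a$ be multiplication by the indicator function of $\{j\colon\omega_j=a\}$. The functions $e_k(j)=n^{-1/2}\zeta^{-jk}$, for $k\in\ZZ_n$, form an orthonormal basis, and
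\begin{equation}\label{eq:basis}
Se_k=\zeta^ke_k,\qquad e_k^*S=\zeta^ke_k^*,\qquad e_l^*\Pi_ae_k=c_a(l-k).
\end{equation}
Since $\prod_{m\neq0}(1-\zeta^m)=n$, the adjugate of $I-\zeta^{-k}S$ is
\begin{equation}\label{eq:adj}
\adj(I-\zeta^{-k}S)=n\,e_ke_k^*.
\end{equation}
For a tuple $\A$ of square matrices of any size, define
\[L(\A)=\sum_{a=1}^rS\Pi_a\otimes A_a.\]
This acts on vector-valued functions by $(L(\A)f)(j+1)=A_{\omega_j}f(j)$. It is a block-cyclic matrix, so block elimination gives
\begin{equation}\label{eq:cyclic}
\det(I-L(\A))=\det(I-A_\omega).
\end{equation}

Let $y_1,y_2$ be the standard basis of $\CC^2$. For $\B=(B_1,\ldots,B_r)\in\Mat_2(\CC)^r$ and $k,l\in\ZZ_n$ define
\begin{gather*}
M(\B)=I-L(\B),\qquad D(\B)=\det M(\B)=\det(I-B_\omega),\\
g_{kl}(\B)=(e_k\otimes y_1)^*\,\adj M(\B)\,(e_l\otimes y_1).
\end{gather*}
The functions $D$ and $g_{kl}$ are polynomials in the entries of $\B$.

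\begin{lemma}\label{le:identity}
We have $D=D'$, and for all $k,l\in\ZZ_n$ and all letters $a$,
\begin{equation}\label{eq:key}
g_{kl}\,c_a(l-k)=g'_{kl}\,c'_a(l-k).
\end{equation}
In particular $g_{kk}=g'_{kk}$ for every $k$.
\end{lemma}

\begin{proof}
The first statement follows on padding $\B$ with zeros. For the second, fix $k$, $l$ and $a$, and define a tuple of $4\times4$ matrices by
\[A_b=\begin{pmatrix}B_b&0&\varepsilon y_1\\ \varepsilon y_1^T&\zeta^{-k}&0\\ 0&\varepsilon\delta_{ab}&\zeta^{-l}\end{pmatrix}\qquad(1\leq b\leq r).\]
Then
\[I-L(\A)=\begin{pmatrix}M_1&0&-\varepsilon E_{13}\\ -\varepsilon E_{21}&M_2&0\\ 0&-\varepsilon E_{32}&M_3\end{pmatrix},\]
where
\begin{gather*}
M_1=M(\B),\qquad M_2=I-\zeta^{-k}S,\qquad M_3=I-\zeta^{-l}S,\\
E_{13}=S\otimes y_1,\qquad E_{32}=S\Pi_a,\qquad E_{21}=S\otimes y_1^T.
\end{gather*}
Any matrix of this shape with invertible diagonal blocks has determinant
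\[\det M_1\det M_2\det M_3\cdot\det\left(I-\varepsilon^3M_1^{-1}E_{13}M_3^{-1}E_{32}M_2^{-1}E_{21}\right).\]
The coefficient of $\varepsilon^3$ in the determinant is therefore
\[-\tr\left(\adj M_1\cdot E_{13}\cdot\adj M_3\cdot E_{32}\cdot\adj M_2\cdot E_{21}\right),\]
and by continuity this remains true when the diagonal blocks are singular. By \eqref{eq:basis} and \eqref{eq:adj}, in our case the coefficient equals
\[-n^2\left(e_k^*E_{21}\,\adj M(\B)\,E_{13}e_l\right)\left(e_l^*S\Pi_ae_k\right)=-n^2\zeta^{k+2l}\,g_{kl}(\B)\,c_a(l-k).\]
By hypothesis and \eqref{eq:cyclic} we have $\det(I-L(\A))=\det(I-L'(\A))$ for all $\varepsilon$, which proves \eqref{eq:key}. For the last statement take $l=k$ and sum over $a$, using $\sum_ac_a(0)=\sum_ac'_a(0)=1$.
\end{proof}

Let
\[\Omega=\{m\in\ZZ_n\colon c_a(m)\neq0\text{ for some }a\},\]
and let $H$ be the subgroup of $\ZZ_n$ generated by $\Omega$. The next lemma is the reason for using a $2\times2$ block.

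\begin{lemma}\label{le:visible}
There exists $\B\in\Mat_2(\CC)^r$ such that $D(\B)=0$ and $g_{kk}(\B)\neq0$ for every $k\in H$.
\end{lemma}

\begin{proof}
Let $Z\subset\Mat_2(\CC)^r$ be the zero set of $D$, and let $\B(s,t)$ denote the tuple all of whose matrices equal $\diag(s,t)$. Since $D(\B(s,0))=1-s^n$ has a simple zero at $s=1$, the point $\B(1,0)$ lies on exactly one irreducible component of $Z$. Call this component $Z_0$. We have $M(\B(1,0))=(I-S)\oplus I$, so $g_{00}(\B(1,0))=n$ by \eqref{eq:adj}. Thus $g_{00}$ does not vanish identically on $Z_0$.

The line $\{\B(1,t)\colon t\in\CC\}$ lies in $Z$ and passes through $\B(1,0)$, so it lies in $Z_0$. Simultaneous conjugation by the connected group $\GL_2(\CC)$ preserves $Z$, and hence preserves each of its components. Consequently $Z_0$ also contains every $\B(t,1)$. Finally $D(\zeta\B)=D(\B)$, so multiplication by $\zeta$ permutes the components of $Z$.

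We claim that $\zeta^{-m}Z_0=Z_0$ for every $m\in\Omega$. Consider the point
\[\B^*=\B(1,\zeta^{-m})=\zeta^{-m}\B(\zeta^m,1),\]
which belongs to both $Z_0$ and $\zeta^{-m}Z_0$. The matrix
\[M(\B^*)=(I-S)\oplus(I-\zeta^{-m}S)\]
is diagonal in the basis of vectors $e_k\otimes y_i$. Exactly two of its diagonal entries vanish, namely those belonging to $e_0\otimes y_1$ and $e_m\otimes y_2$, and the product of the others is $n^2$. Let $\mathcal{X}=(X_1,\ldots,X_r)$ be a perturbation, with $X_b=(x_b^{ij})$. Since $M(\B^*+\mathcal X)=M(\B^*)-L(\mathcal X)$, the leading term of the determinant comes from compressing $L(\mathcal X)$ to these two vectors. By \eqref{eq:basis},
\[D(\B^*+\mathcal{X})=n^2\zeta^m\det\begin{pmatrix}\sum_bc_b(0)x_b^{11}&\sum_bc_b(-m)x_b^{12}\\[3pt] \sum_bc_b(m)x_b^{21}&\sum_bc_b(0)x_b^{22}\end{pmatrix}+O(\|\mathcal{X}\|^3).\]
The four entries are linear forms in disjoint sets of variables. They are all nonzero, since $m\in\Omega$ and $c_b(-m)=\overline{c_b(m)}$. The quadratic part of $D$ at $\B^*$ therefore has rank four. If two different components of $Z$ passed through $\B^*$, then $D$ would be a product of two polynomials vanishing there. Its quadratic part would then be a product of two linear forms, and would have rank at most two. This proves the claim, and it follows that $\zeta^kZ_0=Z_0$ for every $k\in H$.

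Now let $W$ be multiplication by the function $j\mapsto\zeta^{-jk}$. This unitary operator commutes with every $\Pi_a$ and satisfies $We_0=e_k$ and $W^{-1}SW=\zeta^kS$. Conjugation by $W\otimes I$ thus carries $M(\B)$ to $M(\zeta^k\B)$, and so
\[g_{kk}(\B)=g_{00}(\zeta^k\B).\]
Hence for each $k\in H$ the polynomial $g_{kk}$ does not vanish identically on $Z_0$. As $Z_0$ is irreducible, neither does the product of these polynomials.
\end{proof}

We can now prove the theorem. Fix a tuple $\B$ as in Lemma \ref{le:visible}. Both $M(\B)$ and $M'(\B)$ are singular, since $D=D'$, so their adjugates have rank at most one. We may therefore write
\[g_{kl}(\B)=p_kq_l,\qquad g'_{kl}(\B)=p'_kq'_l\]
for suitable complex numbers $p_k,q_k,p'_k,q'_k$. For $k\in H$ we have $p_kq_k=p'_kq'_k\neq0$, so we can define a nonzero number
\[\phi(k)=\frac{q_k}{q'_k}=\frac{p'_k}{p_k}.\]
After multiplying every $q'_k$ by a constant and dividing every $p'_k$ by the same constant, we may assume that $\phi(0)=1$. With $l=k+m$, equation \eqref{eq:key} becomes
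\begin{equation}\label{eq:phase}
c'_a(m)=\frac{\phi(k+m)}{\phi(k)}\,c_a(m)\qquad(k,m\in H).
\end{equation}
If $m\in\Omega$ we can choose $a$ with $c_a(m)\neq0$, and we find that the ratio in \eqref{eq:phase} is independent of $k$. Thus $\phi(k+m)=\phi(k)\phi(m)$ for all $k\in H$ and $m\in\Omega$. Every element of the finite group $H$ is a sum of elements of $\Omega$, so $\phi$ is a character of $H$. It extends to a character of $\ZZ_n$, and hence there is an integer $s$ such that
\begin{equation}\label{eq:shift}
c'_a(m)=\zeta^{sm}c_a(m)
\end{equation}
for all $m\in H$ and all $a$.

For $m\notin H$ we have $c_a(m)=0$. Parseval's identity, applied to the two indicator functions, gives
\[\sum_{m\in\ZZ_n}|c'_a(m)|^2=c'_a(0)=c_a(0)=\sum_{m\in H}|c_a(m)|^2=\sum_{m\in H}|c'_a(m)|^2,\]
so $c'_a$ also vanishes outside $H$. Therefore \eqref{eq:shift} holds for every $m\in\ZZ_n$. By Fourier inversion $\omega'_{j+s}=\omega_j$ for all $j$, and the proof is complete.

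We remark that dimension three is enough when the numbers $n_1,\ldots,n_r$ of occurrences of the letters in $\omega$ have greatest common divisor one. In this case take each $B_b$ to be a scalar. The set $Z=\{\prod_bB_b^{n_b}=1\}$ is then irreducible, so that $\zeta Z_0=Z_0$ automatically, and the rest of the argument is unchanged.

\subsection{Proof of Theorem \ref{th:smp}}

We will use the fact that a polynomial in the real coordinates, with coefficients in $\QQ(i)$, vanishes identically if it vanishes at one generic tuple.

Replace $\omega$ and $\omega'$ by powers having a common length $n$. Powers of two primitive words are rotation equivalent only if the words themselves are, so it suffices to prove that the new words are rotation equivalent.

Since $\rho(A_\omega)=\rho(A_{\omega'})$, the matrices $A_\omega\otimes\overline{A_\omega}$ and $A_{\omega'}\otimes\overline{A_{\omega'}}$ have a common eigenvalue. The resultant of their characteristic polynomials therefore vanishes at the generic tuple $\A$, and hence identically. On real tuples this is the resultant of the characteristic polynomials of $X_\omega\otimes X_\omega$ and $X_{\omega'}\otimes X_{\omega'}$, which is a polynomial in the entries of $\mathcal X=(X_1,\ldots,X_r)$. We conclude that the latter two matrices have a common eigenvalue for every $\mathcal{X}\in\Mat_d(\CC)^r$.

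Let $U\subset\Mat_d(\CC)^r$ be the open set on which the Gershgorin discs of $X_\omega$ are pairwise disjoint, and likewise those of $X_{\omega'}$. On $U$, let $\mu_i$ and $\mu'_i$ be the eigenvalues of these two matrices lying in their respective $i$th discs. These are holomorphic functions.

Let $T$ be the set of tuples all of whose matrices equal the same diagonal matrix $\diag(\tau_1,\ldots,\tau_d)$, where $\tau_1^n,\ldots,\tau_d^n$ are distinct. This set is the complement of a hypersurface in $\CC^d$, so it is connected and lies in a single component $U_0$ of $U$. On $T$ we have $\mu_i=\mu'_i=\tau_i^n$. Conjugation by a permutation matrix preserves $U$ and $T$, and hence $U_0$. It permutes the $\mu_i$ and the $\mu'_i$ in the same way.

The product of all the functions $\mu_i\mu_j-\mu'_k\mu'_l$ vanishes on $U_0$, so one factor vanishes identically there. Evaluating this factor at a point $\mathcal X_0\in T$ where the $\tau_i$ are distinct primes shows that $\{i,j\}=\{k,l\}$. By the permutation symmetry there are two possibilities: either $\mu_i^2\equiv(\mu'_i)^2$ for all $i$, or $\mu_i\mu_j\equiv\mu'_i\mu'_j$ for all $i\neq j$. Near $\mathcal X_0$ the second implies the first, because
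\[\mu_i^2=\frac{(\mu_i\mu_j)(\mu_i\mu_k)}{\mu_j\mu_k}\]
for distinct $i,j,k$. As $\mu_i$ and $\mu'_i$ are equal and nonzero at $\mathcal X_0$, it follows that they agree near $\mathcal X_0$.

The characteristic polynomials of $X_\omega$ and $X_{\omega'}$ thus coincide on a nonempty open set, and hence on all of $\Mat_d(\CC)^r$. Padding with zeros, we see that they coincide on $\Mat_4(\CC)^r$. Theorem \ref{th:words} now gives $\omega\sim\omega'$.

\subsection{Proof of Theorem \ref{th:bar}}

We first record the spectral properties of generic products.

\begin{lemma}\label{le:leading}
Let $\A$ be generic and let $\omega$ be a word. The eigenvalues of $A_\omega$ of largest modulus consist either of one simple eigenvalue in $\KK$ or, when $\KK=\RR$, of a pair of simple complex conjugate eigenvalues whose ratio is not a root of unity.
\end{lemma}

\begin{proof}
Let $\mu_1,\ldots,\mu_d$ be the eigenvalues of $A_\omega$, listed with multiplicity. Suppose that $\KK=\CC$. The discriminant of the characteristic polynomial of $A_\omega\otimes\overline{A_\omega}$ is not the zero polynomial. To see this, give every letter the same diagonal matrix, with entries whose real and imaginary parts are algebraically independent. Hence for generic $\A$ the numbers $\mu_i\overline{\mu_j}$ are distinct, and in particular so are the $|\mu_i|$.

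Suppose that $\KK=\RR$. For each $m\geq1$ apply the same reasoning to the symmetric square of $A_\omega^m$, testing at a diagonal matrix with distinct prime entries. We find that the numbers $(\mu_i\mu_j)^m$ with $i\leq j$ are distinct. Thus the eigenvalues are simple, no ratio of two of them is a root of unity, and two of them have equal modulus only if they are complex conjugates.
\end{proof}

Since $r\geq2$ there is a real tuple whose products span $\Mat_d(\RR)$. This is witnessed by the non-vanishing of a determinant, so the products of the generic tuple $\A$ span $\Mat_d(\KK)$. Hence $\A$ is irreducible and has a Barabanov norm. The conclusions of Theorem \ref{th:smp} and Lemma \ref{le:leading} are unaffected by rescaling, so we may now assume that $\varrho(\A)=1$.

Let $\|\cdot\|_1$ be any Barabanov norm and let $x\neq0$. Choose letters $i_1,i_2,\ldots$ inductively so that the vectors $x_m=A_{i_m}\cdots A_{i_1}x$ all satisfy $\|x_m\|_1=\|x\|_1$. The product along any block of this sequence then has operator norm exactly one. By Birkhoff's theorem on minimal sets, there is a uniformly recurrent sequence all of whose blocks are blocks of $(i_m)$. That sequence is extremal, and so by hypothesis it is periodic. Its primitive period $\omega$ satisfies $\|A_\omega^k\|_1=1$ for all $k$, so $\rho(A_\omega)=1$ and $\omega$ is spectrum maximising.

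By Theorem \ref{th:smp} the rotation class of $\omega$ is the only spectrum maximising product. In particular it does not depend on the norm, the vector or the letters chosen. Fixing $\omega$, we conclude that every sequence $(i_m)$ constructed in this way contains the block $\omega^k$ for every $k$.

The remaining step follows the approach of \cite{Mo1,Pr}. Let $E$ be the invariant subspace of $A_\omega$ belonging to its eigenvalues of modulus one. By Lemma \ref{le:leading}, either $E$ is a line, or it is a real plane on which $A_\omega$ is conjugate to an irrational rotation. In the second case a Barabanov norm is non-increasing along each orbit in $E$, and each nonzero orbit is recurrent and dense in an ellipse, so the norm is constant on these ellipses. In both cases any two Barabanov norms are proportional on $E$.

Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be Barabanov norms, scaled so as to agree on $E$. Given $x\neq0$, construct $(x_m)$ as above for $\|\cdot\|_1$, and let $m_k$ be the end of an occurrence of $\omega^k$. Then $x_{m_k}$ is the image under $A_\omega^k$ of a vector of norm $\|x\|_1$. The other eigenvalues of $A_\omega$ lie inside the unit circle, so a subsequence of $(x_{m_k})$ converges to some $y\in E$. Since $\|x_m\|_2\leq\|x\|_2$ for all $m$,
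\[\|x\|_1=\|y\|_1=\|y\|_2\leq\|x\|_2.\]
Exchanging the two norms gives the reverse inequality, and the proof is complete.

\subsection{Proof of Theorem \ref{th:free}}

Let $k=4$ for the assertion about characteristic polynomials, and $k=6$ for the assertion about traces. Suppose that the invariant in question takes the same value at $g$ and $h$ in every representation $F\to\SL_{2k}(\CC)$. We must show that $g$ and $h$ are conjugate.

For any homomorphism $\chi\colon F\to\CC^*$, the representation $\diag(\chi,\chi,\chi^{-2},1,\ldots,1)$ gives
\[2\chi(g)+\chi(g)^{-2}=2\chi(h)+\chi(h)^{-2}.\]
This is an identity of Laurent polynomials in the values of $\chi$ on a basis, and it forces $g$ and $h$ to have the same image in the abelianisation of $F$. Multiplying the images of the basis elements by nonzero scalars, we see that the invariants agree in every representation $F\to\GL_{2k}(\CC)$.

Let $\Sigma$ consist of a basis of $F$ together with the inverses of its elements. We may assume that $g$ and $h$ are cyclically reduced words over $\Sigma$. The idea is to pass to a limit in which $s$ and $s^{-1}$ behave as independent letters.

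Choose pairwise distinct lines $V_s\subset\CC^2$ for $s\in\Sigma$, and let $P_s$ be the projection onto $V_s$ along $V_{s^{-1}}$. Then $P_s+P_{s^{-1}}=I$, and $P_s$ annihilates $V_t$ only when $t=s^{-1}$. For a word $w=s_1\cdots s_m$ write $P_w=P_{s_1}\cdots P_{s_m}$. Since the $P_s$ have rank one, $\tr P_w\neq0$ whenever $w$ is cyclically reduced.

Given arbitrary matrices $X_s\in\GL_k(\CC)$ for $s\in\Sigma$, and a number $\tau>0$, put
\[R_\tau(s)=\tau X_s\otimes P_s+\tau^{-1}(X_{s^{-1}})^{-1}\otimes P_{s^{-1}}.\]
Then $R_\tau(s)R_\tau(s^{-1})=I$, so $R_\tau$ defines a representation $F\to\GL_{2k}(\CC)$. With $X_w=X_{s_1}\cdots X_{s_m}$ we have
\begin{equation}\label{eq:limit}
\lim_{\tau\to\infty}\tau^{-|w|}\tr R_\tau(w)=\tr X_w\cdot\tr P_w.
\end{equation}
Taking every $X_s$ to be the identity shows that $|g|=|h|$ and $\tr P_g=\tr P_h\neq0$. If the common length is zero we are done. Otherwise \eqref{eq:limit} gives $\tr X_g=\tr X_h$ for all invertible $X_s$, and hence by continuity for all $X_s\in\Mat_k(\CC)$.

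If $k=6$, Theorem \ref{th:words} with alphabet $\Sigma$ now shows that $g$ is a rotation of $h$. If $k=4$, the same argument applies to the cyclically reduced words $g^j$ and $h^j$ for every $j\geq1$. It gives $\tr X_g^j=\tr X_h^j$, so $X_g$ and $X_h$ have the same characteristic polynomial, and Theorem \ref{th:words} applies again. In both cases $g$ and $h$ are conjugate.

Finally, the representations $F\to\SL_{2k}(\CC)$ form an irreducible variety. Those which fail to separate a given non-conjugate pair form a proper subvariety, and there are only countably many pairs. By Baire's theorem some representation separates all of them.

\subsection{Proof of Corollary \ref{co:sep}}

We follow the reduction used in \cite{LLM}. Let $R$ be the representation which sends the basis elements to $8\times8$ matrices of independent indeterminates, and let $\Delta$ be the product of the determinants of these matrices. If $g$ has length at most $\ell$, then the entries of $\Delta^\ell R(g)$ are integer polynomials of degree $O(\ell)$, and the absolute values of their coefficients sum to $e^{O(\ell)}$.

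Let $g$ and $h$ be non-conjugate and of length at most $\ell$. By Theorem \ref{th:free}, the characteristic polynomials of $\Delta^\ell R(g)$ and $\Delta^\ell R(h)$ differ in some coefficient. Let $Q$ be $\Delta$ times the difference. Then $Q$ is a nonzero integer polynomial of degree at most $C_1\ell$, with coefficients bounded by $e^{C_1\ell}$, where $C_1$ depends only on the rank of $F$.

By Chebyshev's estimates there is a constant $C$ such that the product of the primes in $(C_1\ell,C\ell]$ exceeds $e^{C_1\ell}$. For one of these primes $p$, the polynomial $Q$ is nonzero modulo $p$. Since $p>\deg Q$, it takes a nonzero value at some point with coordinates in $\FF_p$. At that point $\Delta\neq0$, and we obtain a homomorphism $F\to\GL_8(\FF_p)$ under which $g$ and $h$ have different characteristic polynomials.

\section{Connections with phase retrieval}\label{se:phase}

The last step in the proof of Theorem \ref{th:words} is a version of a classical argument, going back at least to Adler and Konheim \cite{AK}: a function whose Fourier transform does not vanish is determined up to translation by its triple correlation. When Fourier coefficients vanish this can fail, as in Example 3, and correlations of higher order are needed.

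Gr\"unbaum and Moore \cite{GM} showed that correlations of order at most six determine an integer-valued function on $\ZZ_n$ up to translation; see also Pebody \cite{Pe}. Correlations of order $k$ can be read from the traces of products of $k\times k$ matrices. Their theorem therefore offers another route to the second assertion of Theorem \ref{th:words}, and it was this observation which suggested that a fixed dimension should suffice. Our proof does not use their result. It stays with triple correlations, and replaces two of the three functions by the left and right null vectors of $M(\B)$.

The hypersurface $Z$ in Lemma \ref{le:visible} is an analogue of the Bloch variety of a periodic difference operator, whose irreducibility is a well-studied subject \cite{GKT}. It is also the singular locus of a linear matrix pencil. Helton, Klep and Vol\v{c}i\v{c} \cite{HKV} proved that such loci are irreducible for irreducible pencils, once the matrices substituted are large enough. For the pencils $I-L$ attached to words, Lemma \ref{le:visible} obtains what we need from $2\times2$ matrices, whatever the length of the word.

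In dimension three there is room for the $2\times2$ block or for the second scalar block, but not for both. We do not know whether two words which are not rotation equivalent can have the same characteristic polynomial on all $3\times3$ matrices. If they cannot, then the proofs above give Theorems \ref{th:smp} and \ref{th:bar} for $d=3$ as well, and dimension two is the only exception.

\begin{thebibliography}{99}

\bibitem{AK} R. L. Adler and A. G. Konheim, \emph{A note on translation invariants}, Proc. Amer. Math. Soc. \textbf{13} (1962), 425--428.

\bibitem{Ba} N. E. Barabanov, \emph{On the Lyapunov exponent of discrete inclusions. I}, Automat. Remote Control \textbf{49} (1988), 152--157.

\bibitem{BW} M. A. Berger and Y. Wang, \emph{Bounded semigroups of matrices}, Linear Algebra Appl. \textbf{166} (1992), 21--27.

\bibitem{BL} J. Bochi and P. Laskawiec, \emph{Spectrum maximizing products are not generically unique}, SIAM J. Matrix Anal. Appl. \textbf{45} (2024), 585--600.

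\bibitem{BM} T. Bousch and J. Mairesse, \emph{Asymptotic height optimization for topical IFS, Tetris heaps, and the finiteness conjecture}, J. Amer. Math. Soc. \textbf{15} (2002), 77--111.

\bibitem{GKT} D. Gieseker, H. Kn\"orrer and E. Trubowitz, \emph{The geometry of algebraic Fermi curves}, Academic Press, 1993.

\bibitem{GM} F. A. Gr\"unbaum and C. C. Moore, \emph{The use of higher-order invariants in the determination of generalized Patterson cyclotomic sets}, Acta Cryst. A \textbf{51} (1995), 310--323.

\bibitem{GP1} N. Guglielmi and V. Yu. Protasov, \emph{Exact computation of joint spectral characteristics of linear operators}, Found. Comput. Math. \textbf{13} (2013), 37--97.

\bibitem{GP2} N. Guglielmi and V. Yu. Protasov, \emph{Invariant polytopes of sets of matrices with application to regularity of wavelets and subdivisions}, SIAM J. Matrix Anal. Appl. \textbf{37} (2016), 18--52.

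\bibitem{HKV} J. W. Helton, I. Klep and J. Vol\v{c}i\v{c}, \emph{Geometry of free loci and factorization of noncommutative polynomials}, Adv. Math. \textbf{331} (2018), 589--626.

\bibitem{Ho} R. D. Horowitz, \emph{Characters of free groups represented in the two-dimensional special linear group}, Comm. Pure Appl. Math. \textbf{25} (1972), 635--649.

\bibitem{LW} J. C. Lagarias and Y. Wang, \emph{The finiteness conjecture for the generalized spectral radius of a set of matrices}, Linear Algebra Appl. \textbf{214} (1995), 17--42.

\bibitem{LLM} S. Lawton, L. Louder and D. B. McReynolds, \emph{Decision problems, complexity, traces, and representations}, Groups Geom. Dyn. \textbf{11} (2017), 165--188.

\bibitem{LT} W. Lin and X. Tian, \emph{Uniqueness of ergodic optimization of top Lyapunov exponent for typical matrix cocycles}, arXiv:2112.12451.

\bibitem{Mae} M. Maesumi, \emph{Optimal norms and the computation of joint spectral radius of matrices}, Linear Algebra Appl. \textbf{428} (2008), 2324--2338.

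\bibitem{Mo1} I. D. Morris, \emph{Criteria for the stability of the finiteness property and for the uniqueness of Barabanov norms}, Linear Algebra Appl. \textbf{433} (2010), 1301--1311.

\bibitem{Pe} L. Pebody, \emph{The reconstructibility of finite abelian groups}, Combin. Probab. Comput. \textbf{13} (2004), 867--892.

\bibitem{Pr} V. Yu. Protasov, \emph{The Barabanov norm is generically unique, simple, and easily computed}, SIAM J. Control Optim. \textbf{60} (2022), 2246--2267.

\bibitem{RS} G.-C. Rota and W. G. Strang, \emph{A note on the joint spectral radius}, Indag. Math. \textbf{22} (1960), 379--381.

\bibitem{Wi} F. Wirth, \emph{The generalized spectral radius and extremal norms}, Linear Algebra Appl. \textbf{342} (2002), 17--40.

\end{thebibliography}
\end{document}
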